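\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}\ }
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\title{Upper bounds on envelopes of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lower envelope of $n$ univariate polynomials of degree at most $d$ has at most $\lambda_d(n)$ pieces, where $\lambda_d(n)$ is the maximum length of a Davenport--Schinzel sequence of order $d$ on $n$ symbols. For $d\ge 6$ this bound is $n2^{\Theta(\alpha(n)^t)}$, with $t=\lfloor d/2\rfloor-1$ and $\alpha$ the inverse Ackermann function. It has been an open problem whether polynomials can attain it.

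We show that for $d\ge6$ they cannot. For every fixed $d$, the envelope has at most $n2^{O(\alpha(n))}$ pieces, even if each polynomial is restricted to an interval of its own. Thus the power of $\alpha(n)$ in the exponent does not grow with the degree. One step of the proof resembles the geometric stepping-up mechanism of Eli\'a\v{s}, Matou\v{s}ek, Rold\'an-Pensado, and Safernov\'a.
\end{abstract}

\section{Introduction}

\heading{Lower envelopes and Davenport--Schinzel sequences.}
Consider $n$ continuous real functions, each defined on an interval. Let $x$ run from left to right, record the function with the smallest value at $x$ whenever it is unique, and delete immediate repetitions. The result is the \emph{envelope sequence}, and its length is the \emph{complexity} of the lower envelope.

We say that a sequence has \emph{order at most $s$} if it contains no alternating subsequence $abab\cdots$ of length $s+2$ with $a\ne b$. Let $\lambda_s(n)$ be the maximum length of such a sequence on $n$ symbols with no immediate repetitions. If every two of the functions agree in at most $s$ points, then the complexity is at most $\lambda_s(n)$ for functions defined on all of $\R$, and at most $\lambda_{s+2}(n)$ in general. These sequences go back to Davenport and Schinzel \cite{DS}. The book \cite{SA} describes their many uses in geometry.

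The growth of $\lambda_s$ is expressed through the inverse Ackermann function. Following Pettie \cite{Pet}, we put $A_1(j)=2^j$, $A_k(1)=2$, and
\[
A_k(j)=w\cdot A_{k-1}(w),\quad\text{where } w=A_k(j-1)\qquad(k,j\ge2),
\]
and we let $\alpha(n)$ be the least $k$ with $A_k(3)\ge n$. By the work of Hart and Sharir \cite{HS}, Agarwal, Sharir, and Shor \cite{ASS}, Nivasch \cite{Niv}, and Pettie \cite{Pet}, we have\footnote{The degree $d$ and the order $s$ are fixed throughout, and constants hidden in asymptotic notation may depend on them.}
\[
\lambda_3(n)=\Theta(n\alpha(n)),\qquad \lambda_4(n)=\Theta(n2^{\alpha(n)}),\qquad \lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)}),
\]
and, for $s\ge6$,
\begin{equation}\label{e:lambda}
\lambda_s(n)=n\,2^{(1+o(1))\alpha(n)^t/t!},\qquad t=\lfloor s/2\rfloor-1.
\end{equation}

\heading{The realization problem.}
For arbitrary continuous functions the bounds above cannot be improved. The functions met in applications are much more special, and the basic example is given by polynomials. By an \emph{arc of degree at most $d$} we mean a polynomial of degree at most $d$ restricted to an interval, possibly to all of $\R$. The general theory bounds the complexity by $\lambda_d(n)$ for polynomials and by $\lambda_{d+2}(n)$ for arcs.

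Wiernik and Sharir \cite{WS} proved that line segments attain $\Theta(\lambda_3(n))$. Pettie \cite[Section~8]{Pet} poses the open question of whether this result extends to polynomials or arcs of higher degree. We know of no earlier upper bound for them that improves on the Davenport--Schinzel bound. The closest work in spirit is by Nivasch \cite{Zone}, who used geometry to exclude certain patterns for segments with endpoints on a parabola, without obtaining a better asymptotic bound.

\heading{A stronger upper bound.}
We answer the question in the negative for polynomials of every degree $d\ge6$ and for arcs of every degree $d\ge4$.

\begin{theorem}\label{t:main}
For every $d\ge1$ there is a constant $C=C(d)$ such that the lower envelope of $n$ arcs of degree at most $d$ has complexity at most $n\,C^{\alpha(n)}$.
\end{theorem}

Sections~\ref{s:upper} and~\ref{s:merge} contain the proof. Comparing the theorem with \eqref{e:lambda}, we see that raising the degree does not help even for sequences of order~$6$.

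\begin{corol}
For every $d$, some Davenport--Schinzel sequence of order $6$ is not a subsequence of the envelope sequence of any family of arcs of degree at most~$d$.
\end{corol}

Envelopes of polynomials also govern the problems on moving points introduced by Atallah \cite{Ata}. If the coordinates of the points are polynomials of degree at most $k$ in time, then the squared distances are polynomials of degree at most $2k$. This gives the following improvement, for $k\ge3$, of the bounds $\lambda_{2k}(n)$ and $\lambda_{2k}(\binom n2)$.

\begin{corol}
Let $n$ points move in a Euclidean space along polynomial trajectories of bounded degree, with no two distances equal at all times. Then the nearest neighbor of a given point changes at most $n2^{O(\alpha(n))}$ times, and the closest pair changes at most $n^22^{O(\alpha(n))}$ times.
\end{corol}

We prove no lower bounds here, and we do not optimize the constant $C(d)$. Whether Theorem~\ref{t:main} extends to all semialgebraic functions of bounded description complexity remains open.

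\heading{Stepping up and differences.}
One step of our proof resembles the geometric stepping-up construction of Eli\'a\v{s}, Matou\v{s}ek, Rold\'an-Pensado, and Safernov\'a \cite{EMRS}. They place points $\sum_i\alpha_i\varepsilon^i(1,p_i)\in\R^{d+1}$ on widely separated scales. In the difference of two such points the common part cancels, and after a projection to $\R^d$ one sees approximately a single point $p_i$. So sign information passes from one level of a hierarchy to the next by taking differences, at the price of one dimension.

We use no theorem of \cite{EMRS}, but we similarly take differences of polynomials, regarded as points of $\R^{d+1}$. We measure the contact of two polynomials on an interval by the number of sign changes in the Bernstein coefficients of their difference. Suppose that $f_a$ and $f_b$ have contact $w$ with a third polynomial $f_c$, at two places chosen from a suitable configuration with separated scales. In the difference of $f_a-f_c$ and $f_b-f_c$ the common part $f_c$ cancels, and a projection to $\R^d$ reveals $w-1$ sign changes. On a lower envelope, a parity argument restores the lost sign change before the next such step. Hence a high contact, once present, persists on all coarser scales.

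The usual recursion for $\lambda_s(n)$ has about $\alpha(n)$ levels, and each of them may cost a large factor. We show that every costly level raises the contact by~$2$. The contact never exceeds $d$, so only boundedly many levels are costly.

The layered recursion is that of \cite{HS,ASS,Niv,Pet}, and our count of merging steps is reminiscent of the analysis of union--find \cite{Tar}. The new ingredients are the cliques carried through the recursion and the way of merging them.

\section{Upper bound for polynomial arcs}\label{s:upper}

In this section we derive Theorem~\ref{t:main} from a merging statement, Proposition~\ref{p:merge}. We fix $d\ge1$. Every arc $a$ has degree at most $d$, and $f_a$ denotes its polynomial.

\heading{Marks and systems.}
Given a finite family of arcs, a \emph{mark} of an arc $a$ is a point $x$ of its domain such that $f_a(x)<f_b(x)$ for all other arcs $b$ defined at $x$. A \emph{system} $S$ consists of $m$ consecutive compact intervals, called \emph{blocks}, and a finite set of marks. Each mark lies in the interior of a block, and no arc has two marks in the same block. We write $|S|$ for the number of marks and $n$ for the number of arcs that have marks. The \emph{order} of $S$ is the order of the sequence of arcs obtained by reading the marks from left to right.

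\heading{Counting sign changes.}
The \emph{blossom} of a polynomial $g$ of degree at most $d$ is the unique symmetric function $g[z_1,\ldots,z_d]$ that is affine in each argument and satisfies $g[x,\ldots,x]=g(x)$; see \cite{Ram}. It depends linearly on $g$. We write $p^\ell$ for an argument $p$ repeated $\ell$ times. For $p<q$, let $V(g,[p,q])$ be the number of sign changes in the sequence of \emph{Bernstein coefficients}
\[
g[p^{d-\ell},q^\ell],\qquad \ell=0,1,\ldots,d.
\]

We require every system to be generic, in the following sense: for distinct arcs $a,b$, the blossom of $f_a-f_b$ does not vanish on any tuple of marks and block endpoints. This can be achieved by adding small generic constants to the polynomials, which preserves the marks. All blossom arguments below are marks or block endpoints, so no zero values will occur.

The next facts are classical; part (iii) goes back to Schoenberg \cite{Sch}.

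\begin{lemma}\label{l:V}
\begin{enumerate}
\item[\rm(i)] $V(g,[p,q])\le d$, and this number is odd if and only if $g(p)g(q)<0$.
\item[\rm(ii)] For $p<y<q$, the sequence $(g[p^{d-1-\ell},y,q^\ell])_{\ell=0}^{d-1}$ has at most $V(g,[p,q])$ sign changes.
\item[\rm(iii)] If intervals $W_1,\ldots,W_t\subseteq W$ have disjoint interiors, then $\sum_i V(g,W_i)\le V(g,W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bernstein sequence has $d+1$ terms and runs from $g(p)$ to $g(q)$, which gives (i). Let \emph{row $r$} be the sequence $(g[p^{d-r-\ell},y^r,q^\ell])_{\ell=0}^{d-r}$. Each term of row $r+1$ is a convex combination of two consecutive terms of row $r$. Inserting it between them does not alter the number of sign changes, and deleting terms cannot increase that number. This proves (ii).

Now start with row $0$, and repeatedly insert the next row and delete the inner terms of the previous one. We end with the Bernstein sequences for $[p,y]$ and $[y,q]$, joined at the term $g(y)$. Hence $V(g,[p,y])+V(g,[y,q])\le V(g,[p,q])$, and (iii) follows by repeated subdivision.
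\end{proof}

\heading{Cliques.}
A set of marks of distinct arcs is a \emph{$v$-clique on an interval $W$} if the marks lie in $W$ and $V(f_a-f_b,W)\ge v$ for every two of these arcs. By Lemma~\ref{l:V}(iii), it is then also a $v$-clique on every larger interval. Let $\kappa_v(S)$ be the least number of parts in a partition of the marks of $S$ into $v$-cliques on blocks. We have
\begin{equation}\label{e:kappa}
\kappa_1(S)\le m+2n,\qquad\text{and}\qquad \kappa_v(S)=|S|\ \text{ for } v>d.
\end{equation}
For the first bound, make the first and the last mark of each arc into singletons. The arc of any other mark is defined on the whole block of that mark. The difference of two such arcs in the same block has opposite signs at their two marks, so the remaining marks of each block form a $1$-clique.

The geometric core of the proof is the following statement. It says that one arc can be used to halve the number of cliques it belongs to.

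\begin{prop}[Merging]\label{p:merge}
There is an integer $K=K(d)\ge2$ with the following property. Let $v$ be odd, and let $W_1,\ldots,W_K$ be subintervals of an interval $U$, with disjoint interiors. Let an arc $c$ have a mark $t_i$ in the interior of each $W_i$, and let $X_i$ be a possibly empty set of marks such that $X_i\cup\{t_i\}$ is a $v$-clique on $W_i$. Suppose that the marks of $X=\bigcup_iX_i$ belong to distinct arcs, all different from $c$ and defined on the whole of $U$. Then $X$ can be partitioned into at most $K/2$ sets that are $v$-cliques on~$U$.
\end{prop}

We postpone the proof to Section~\ref{s:merge}.

\heading{Hierarchies of cells.}
A \emph{hierarchy of height $j$} on a system is a sequence of partitions into intervals, each coarser than or equal to the previous one. The intervals of the $r$th partition, $0\le r\le j$, are called \emph{$r$-cells}. The $0$-cells are the blocks, and there is only one $j$-cell. We call an arc $a$ \emph{binary} in an $r$-cell $L$ if, for every $u$ with $1\le u\le r$ and every $u$-cell in $L$, the marks of $a$ occupy at most two of its $(u-1)$-cells.

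\begin{lemma}\label{l:binary}
Let a system of order at most $s$, $s\ge1$, have a hierarchy of height $j$. We can declare at most $2j^sm$ marks exceptional so that an arc has at most $4^s$ non-exceptional marks in every cell in which it is binary.
\end{lemma}

\begin{proof}
A mark $x$ of $a$ \emph{forks right at $u$} if $a$ has a mark that lies in the $u$-cell of $x$ and to the right of the $(u-1)$-cell of $x$. Forking left is defined symmetrically.

Suppose that two marks in one block fork right at the same $s$ values of $u$. Then there are $s+1$ disjoint intervals, each containing marks of both arcs. This gives an alternation of length $s+2$, which is impossible. So each block has at most $\binom js$ marks that fork right at $s$ or more values, and similarly for left. We declare all these marks exceptional.

If $a$ is binary in $L$, then the cells inside $L$ containing marks of $a$ form a tree in which every node has at most two children. Its leaves correspond to the marks of $a$ in $L$. A non-exceptional leaf has fewer than $2s$ ancestors with two children, and there are at most $2^{2s}$ such leaves.
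\end{proof}

The \emph{rank} of an arc is the least $r\ge1$ such that all its marks lie in one $r$-cell. The rank of a mark is the rank of its arc. For an arc $a$ of rank $r\ge2$, a \emph{visit} is a pair $(a,L)$, where $L$ is an $(r-1)$-cell containing a mark of $a$. The arc has at least two visits. Its first and last visits are \emph{outer}, and the others are \emph{inner}. For an inner visit $(a,L)$, the arc $a$ is defined on all of $L$.

The next lemma moves cliques up the hierarchy. The number of resulting cliques does not depend on the height.

\begin{lemma}[Lifting]\label{l:lift}
Let $R$ be a set of marks taken from inner visits, at most one from each. Let each $x\in R$ have an integer \emph{deadline} $u(x)$ with $1\le u(x)\le\rank(x)$, and let $v$ be odd. Suppose that $R$ is partitioned into $\kappa$ sets, each satisfying the condition
\begin{itemize}
\item[$(*)$] the set is a $v$-clique on a $\tau$-cell, for some $\tau$ smaller than all its deadlines.
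\end{itemize}
Then $R$ can be partitioned into at most $2\kappa+Kn$ sets $Y$, each with integers $\tau<r$ such that $Y$ is a $v$-clique on a $\tau$-cell and
\[
\tau<u(x)\le r\le\rank(x)\qquad\text{for all }x\in Y.
\]
\end{lemma}

\begin{proof}
We perform steps $r=1,2,\ldots,j$. Before step $r$, the marks not yet output all have rank at least $r$, and they are partitioned into \emph{current cliques} satisfying $(*)$. We start with the given partition.

In step $r$, call a current clique \emph{active} if it contains a mark of rank $r$. Choose one such mark, and call its arc the \emph{pivot} of the clique. This mark has deadline at most $r$, so $\tau<r$, and the clique is a $v$-clique on an $(r-1)$-cell. From each active clique we remove all marks with deadline at most $r$, and we output them as one set $Y$. This set has the required properties. No marks of rank $r$ remain.

Consider the active cliques with the same pivot $c$. They lie in distinct $(r-1)$-cells, since $R$ has at most one mark from each visit of $c$, and all these cells lie in one $r$-cell $U$. Divide these cliques into batches of $K$, with fewer than $K$ left over.

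The marks remaining in a batch have deadline, and hence rank, greater than $r$. For each of them, $U$ is therefore contained in the cell of its visit. So they belong to distinct arcs, all defined on $U$. By Proposition~\ref{p:merge}, we can replace the $K$ remainders in the batch by at most $K/2$ cliques on $U$. These satisfy $(*)$ with $\tau=r$. All other current cliques keep their $\tau$, and the step is complete.

After step $j$ all marks have been output. The number of current cliques never increases, and each batch decreases it by at least $K/2$. Hence there are at most $2\kappa/K$ batches in all, and they account for at most $2\kappa$ output sets. An arc can be a pivot in only one step, so the leftover cliques account for at most $Kn$ output sets.
\end{proof}

\heading{The recursion.}
Fix an integer $m_0$. Let $\Gamma_s\ge1$ be the least number such that
\[
|S|\le\Gamma_s\cdot(n+m)
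\]
for all systems of order at most $s$ with $m\le m_0$ blocks. It is finite, since $|S|\le m_0n$. In a system of order $0$ at most one arc has marks, so $\Gamma_0=1$. Let $h(v)$ be the number of odd integers $v'$ with $v\le v'\le d$.

\begin{lemma}\label{l:rec}
For every $s\ge1$ there is a constant $C_s$, depending only on $d$ and $s$, such that the following holds for all $k,j\ge1$ and all odd $v\ge1$. If $S$ has order at most $s$ and $m\le\min\{m_0,A_k(j)^s\}$ blocks, then
\[
|S|\le C_s^{\,k}\,\Gamma_{s-1}^{\,h(v)}\bigl(n+\kappa_v(S)+j^sm\bigr).
\]
\end{lemma}

\begin{proof}
We take $C_s=\max\{4^s+2s^s,\ 2^s+2+6K(4^s+1)\}$ and use induction on $k$. The case $v>d$ follows from \eqref{e:kappa}, so let $v\le d$. Then $h(v+2)=h(v)-1\ge0$. We abbreviate
\[
\Gamma=\Gamma_{s-1},\qquad\kappa=\kappa_v(S),\qquad E=n+\kappa+j^sm.
\]

For $k=1$ we have $m\le2^{js}$. In the dyadic hierarchy of height $js$, every arc is binary in the top cell. Lemma~\ref{l:binary} gives $|S|\le4^sn+2(js)^sm\le C_sE$.

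Now let $k\ge2$. For $1\le r\le j$, let the $r$-cells be groups of $A_k(r)^s$ consecutive blocks, the last group possibly being shorter. This is a hierarchy, because $A_k(r-1)$ divides $A_k(r)$. The arcs of rank $1$ have at most $2^sn$ marks in total. Call an inner visit $(a,L)$ \emph{light} if $a$ is binary in $L$, and \emph{heavy} otherwise. Let $N_{\rm light}$ and $N_{\rm heavy}$ be the numbers of such visits.

\smallskip
\emph{From marks to visits.}
By Lemma~\ref{l:binary}, the light visits contain at most $4^sN_{\rm light}+2j^sm$ marks.

For the other visits, fix $r\ge2$ and an $(r-1)$-cell $L$. Consider the arcs of rank $r$ whose visit to $L$ is heavy or outer. Split them into those having a mark to the left of $L$ and the rest, which have a mark to the right of $L$. Within either class, an alternation inside $L$ can be prolonged by a mark outside $L$. So the marks of each class in $L$ form a system of order at most $s-1$, to which the definition of $\Gamma$ applies. There are at most $2n$ outer visits. Summing over $L$ and $r$, we obtain
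\begin{equation}\label{e:marks}
|S|\le 2^sn+2j^sm+4^sN_{\rm light}+\Gamma\cdot(N_{\rm heavy}+2n+2jm).
\end{equation}

\smallskip
\emph{Light visits.}
Choose one mark from each light visit, and let its deadline be its rank. An optimal partition of $S$ into $v$-cliques on blocks induces a partition of the chosen marks that satisfies $(*)$ with $\tau=0$. Lemma~\ref{l:lift} partitions them into at most $2\kappa+Kn$ sets. Each set consists of marks of a single rank $r$ and is a $v$-clique on an $(r-1)$-cell.

For $r\ge2$ and an $r$-cell $U$, form a system $S_U$. Its blocks are the $(r-1)$-cells in $U$, and its marks are the chosen marks of rank $r$ in $U$. It has order at most $s$. With $w=A_k(r-1)$, it has at most $A_{k-1}(w)^s$ blocks, so the inductive hypothesis applies to it with $w$ in place of $j$.

Each arc occurs in at most one $S_U$, and the numbers $\kappa_v(S_U)$ sum to at most $2\kappa+Kn$. We only need the ranks $r$ that occur. For these $m>w^s$, and so the number of $(r-1)$-cells is $\lceil m/w^s\rceil\le2m/w^s$. Thus the last terms in the inductive bounds sum to at most $2m$ for each $r$. Altogether,
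\begin{equation}\label{e:light}
N_{\rm light}\le C_s^{k-1}\Gamma^{h(v)}(n+2\kappa+Kn+2jm)\le6K\,C_s^{k-1}\Gamma^{h(v)}E.
\end{equation}

\smallskip
\emph{Heavy visits.}
For a heavy visit $(a,L)$, there are $u<\rank(a)$ and a $u$-cell in $L$ in which the marks of $a$ occupy three $(u-1)$-cells. Choose a mark $x$ of $a$ in the middle one of the three, and give it the deadline $u(x)=u$. As before, the chosen marks have a partition into at most $\kappa$ sets satisfying $(*)$. Lemma~\ref{l:lift} gives at most $2\kappa+Kn$ sets $Y$.

Consider one such $Y$, with its integers $\tau<r$, and let $W$ be the $\tau$-cell on which it is a $v$-clique. Since $\tau\le u(x)-1$, the arc of each $x\in Y$ has marks on both sides of $W$ within the $u(x)$-cell of $x$. Split $Y$ into two parts,
\[
Y_{r-1}=\{x\in Y:u(x)\le r-1\},\qquad Y_r=\{x\in Y:u(x)=r\}.
\]
For $\rho\in\{r-1,r\}$, let $W_\rho$ be the $\rho$-cell containing $W$. All marks of $Y_\rho$ have rank greater than $\rho$, so their arcs are defined on $W_\rho$.

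Let $a,b$ be two of these arcs. Both have marks in $W_\rho$ to the left of $W$, and $f_a-f_b$ has opposite signs at these two marks. The same holds to the right of $W$. Parts (i) and (iii) of Lemma~\ref{l:V} now give
\[
V(f_a-f_b,W_\rho)\ge1+v+1.
\]
So $Y_\rho$ is a $(v+2)$-clique on $W_\rho$.

We have partitioned the chosen marks into at most $4\kappa+2Kn$ sets. If we reset every deadline to the rank, these sets satisfy $(*)$ with $v+2$ in place of $v$. A second application of Lemma~\ref{l:lift} gives at most $8\kappa+5Kn$ sets, each consisting of marks of a single rank $r$ and forming a $(v+2)$-clique on an $(r-1)$-cell. We define systems $S_U$ as in the light case and apply the inductive hypothesis with $v+2$. This yields
\begin{equation}\label{e:heavy}
N_{\rm heavy}\le C_s^{k-1}\Gamma^{h(v)-1}(n+8\kappa+5Kn+2jm)\le6K\,C_s^{k-1}\Gamma^{h(v)-1}E.
\end{equation}

The factor $\Gamma$ saved in \eqref{e:heavy} pays for the factor $\Gamma$ in \eqref{e:marks}. Indeed, substituting \eqref{e:light} and \eqref{e:heavy} into \eqref{e:marks} gives
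\[
|S|\le(2^s+2\Gamma)E+6K(4^s+1)\,C_s^{k-1}\Gamma^{h(v)}E\le C_s^k\,\Gamma^{h(v)}E.\qedhere
\]
\end{proof}

\heading{Proof of Theorem~\ref{t:main}.}
Apply Lemma~\ref{l:rec} with $k=\alpha(m_0)$, $j=3$, and $v=1$. Together with \eqref{e:kappa}, it gives
\[
\Gamma_s\le(3^s+3)\,C_s^{\alpha(m_0)}\,\Gamma_{s-1}^{\,d}.
\]
Since $\Gamma_0=1$, induction on $s$ shows that $\Gamma_{d+2}\le2^{O(\alpha(m_0))}$, with a constant depending only on~$d$.

Now consider the envelope sequence of $n$ arcs, and choose a mark for each of its terms. The sequence has order at most $d+2$, so each pair of arcs is adjacent in it at most $d+2$ times. Hence a contiguous part containing $z$ distinct arcs has length at most $(d+3)z^2$. Put $m_0=(d+3)n^2$ and $z=\lceil2\Gamma_{d+2}\rceil$. We have $\alpha(m_0)\le\alpha(n)+O(1)$, and so $z\le2^{O(\alpha(n))}$.

Cut the sequence greedily into maximal contiguous parts with at most $z$ distinct arcs. Let $m\le m_0$ be the number of parts other than the last one. Each of these contains exactly $z$ arcs. We use them as blocks, keep one mark of each arc in each block, and make the resulting system generic. Then
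\[
zm\le\Gamma_{d+2}\cdot(n+m)\le\tfrac z2(n+m),
\]
and thus $m\le n$. The envelope sequence therefore has length at most $(n+1)(d+3)z^2\le n2^{O(\alpha(n))}$.
\proofend

\section{Merging cliques}\label{s:merge}

It remains to prove Proposition~\ref{p:merge}. We first give a condition under which taking a difference loses at most one sign change. Then we construct configurations with separated scales on which this condition usually holds. As before, all blossom values that occur are nonzero.

\heading{Algebraic lemmas.}
A \emph{frame} is a quadruple $(p,p',q',q)$ with $p\le p'<q'\le q$. The \emph{signature} of a polynomial $g$ on this frame is the vector $\sigma$ given by $\sigma_\ell=\sgn g[p^{d-\ell},q^\ell]$, $0\le\ell\le d$. We call $g$ \emph{stable} on the frame if, for all $\ell=0,1,\ldots,d-1$,
\begin{align}
\sgn g[p^{d-1-\ell},p',q^\ell]&=\sigma_\ell,\label{e:left}\\
\sgn g[p^{d-1-\ell},q',q^\ell]&=\sigma_{\ell+1}.\label{e:right}
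\end{align}
Informally, the sign changes of $g$ on $[p,q]$ take place between $p'$ and $q'$.

\begin{lemma}\label{l:diff}
Let $g_1$ be stable on $(p,p_1',q_1',q)$ and let $g_2$ be stable on $(p,p_2',q_2',q)$, where $q_1'\le p_2'$. If they have the same signature, with $w$ sign changes, then $V(g_1-g_2,[p,q])\ge w-1$.
\end{lemma}

\begin{proof}
Put $y=q_1'$, so that $p<y<q$. Consider the projection $\pi$ from the space of polynomials of degree at most $d$ to $\R^d$ given by
\[
\pi(g)_\ell=g[p^{d-1-\ell},y,q^\ell],\qquad 0\le\ell\le d-1.
\]
By \eqref{e:right}, $\pi(g_1)_\ell$ has sign $\sigma_{\ell+1}$. Since $y\in[p,p_2']$, the number $\pi(g_2)_\ell$ is a convex combination of $g_2[p^{d-\ell},q^\ell]$ and $g_2[p^{d-1-\ell},p_2',q^\ell]$. By \eqref{e:left}, it has sign $\sigma_\ell$.

So at each of the $w$ indices $\ell$ with $\sigma_\ell\ne\sigma_{\ell+1}$, the number $\pi(g_1-g_2)_\ell$ has sign $\sigma_{\ell+1}$. These $w$ signs alternate, and Lemma~\ref{l:V}(ii) finishes the proof.
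\end{proof}

\begin{lemma}\label{l:grid}
Let $B=4d^2$. Let $[p_\eta,p_\eta']$, $1\le\eta\le B$, and $[q_\xi',q_\xi]$, $1\le\xi\le B$, be pairwise disjoint intervals, possibly single points. Suppose that those of the first family lie to the left of those of the second. Then $g$ is stable on at least half of the $B^2$ frames $(p_\eta,p_\eta',q_\xi',q_\xi)$.
\end{lemma}

\begin{proof}
Fix $\xi$ and $\ell$, and write $q=q_\xi$. The polynomial $G(x)=g[x^{d-\ell},q^\ell]$ has degree at most $d-\ell$. For this degree, its blossom is $g[\,\cdot\,,q^\ell]$. If \eqref{e:left} fails for $\eta$, then $p_\eta<p_\eta'$, and the first two Bernstein coefficients of $G$ on $[p_\eta,p_\eta']$ have opposite signs. By Lemma~\ref{l:V}, applied with $d-\ell$ in place of $d$, this happens for at most $d$ values of $\eta$.

Summing over $\ell$ and $\xi$, we find that \eqref{e:left} fails on at most $d^2B$ frames. By symmetry, the same bound holds for \eqref{e:right}. Finally, $2d^2B=B^2/2$.
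\end{proof}

\heading{Combs.}
We need long sequences in which every member sees such a grid of frames. Let $M$ be a positive integer. For $r=M,M-1,\ldots,1$, define
\[
Q_r=6B\prod_{r<u\le M}Q_u^{B}.
\]
A \emph{comb} is specified by an integer $y_0$ and two vectors of digits $\xi,\eta\in\{1,\ldots,B\}^M$. We put $D_0=1$ and, for $r=1,\ldots,M$,
\[
D_r=D_{r-1}Q_r^{\xi_r},\qquad i_r=y_{r-1}+3\eta_rD_{r-1},\qquad y_r=i_r+D_r.
\]
Thus $y_0<i_1<y_1<\cdots<i_M<y_M$. We call $i_1,\ldots,i_M$ the \emph{teeth} of the comb.

The scales are separated on two levels, as in a twice iterated construction from \cite{EMRS}. The gaps $D_r$ grow rapidly, and $\log D_r=\sum_{u\le r}\xi_u\log Q_u$ is itself a sum of digits with rapidly decreasing weights.

\begin{lemma}\label{l:comb}
Fix $r$, the position $i_r$, and all digits except $\xi_r$ and $\eta_r$. Then $[y_0,y_{r-1}]$ depends only on $\eta_r$, and its $B$ possible values are pairwise disjoint. Likewise, $[y_r,y_M]$ depends only on $\xi_r$, and its $B$ possible values are pairwise disjoint.
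\end{lemma}

\begin{proof}
The claims about dependence follow directly from the definition. Since $D_u\ge6BD_{u-1}$, we have $y_u-y_{u-1}\le\frac32D_u$, and hence $y_u-y_0\le2D_u$ for all $u$. So the points of $[y_0,y_{r-1}]$ have distance from $i_r$ between $3\eta_rD_{r-1}$ and $(3\eta_r+2)D_{r-1}$. These ranges are disjoint for distinct $\eta_r$.

The points of $[y_r,y_M]$ have distance from $i_r$ at least $D_r$ and at most
\[
2D_M\le2D_r\prod_{u>r}Q_u^B<Q_rD_r.
\]
So this distance lies in $[D_{r-1}Q_r^{\xi_r},D_{r-1}Q_r^{\xi_r+1})$, and these ranges are disjoint for distinct $\xi_r$.
\end{proof}

We also use the $\varepsilon$-net theorem of Haussler and Welzl \cite{HW}, in the following form. \emph{For every $\Delta$ there is $T_0$ with the following property. Let $\mathcal F$ be a family of subsets of a finite set $\Omega$, of VC-dimension at most $\Delta$, such that each member contains at least half of $\Omega$. Then, with probability at least $0.95$, a sample of $T_0$ or more independent uniform elements of $\Omega$ meets every member of $\mathcal F$.}

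\heading{Proof of Proposition~\ref{p:merge}.}
We first choose the constants. Stability of $g$ on a frame is determined by the signs of $3d+1$ linear forms in the $d+1$ coefficients of $g$. For $N$ frames, these forms have $O(N^{d+1})$ sign patterns. Hence, for any collection of frames, the subsets on which individual polynomials are stable form a family of VC-dimension at most some $\Delta=\Delta(d)$.

Let $T_0$ correspond to this $\Delta$. Let $T$ be an integer such that a Poisson variable with mean $T$ is at least $T_0$ with probability at least $0.95$. Note that $T$ depends only on $d$. Put $M=10\cdot2^{d+1}T$, let $\Lambda$ be the maximum of $y_M-y_0$ over all combs with $M$ teeth, and set $K=20\Lambda$.

Number the intervals so that $t_1<\cdots<t_K$. For a mark $x\in X$ with arc $a$, let $g_x=f_a-f_c$. Since $a$ is defined on $U$ and the $t_i$ are marks of $c$,
\begin{equation}\label{e:pos}
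g_x(t_i)>0\qquad\text{for all }i=1,\ldots,K.
\end{equation}

We consider only combs contained in $\{1,\ldots,K\}$; there are at most $KB^{2M}$ of them. Such a comb assigns to its tooth $i_r$ the frame
\[
(t_{y_0},\,t_{y_{r-1}},\,t_{y_r},\,t_{y_M}).
\]
We say that the comb \emph{suits} a mark $x\in X_{i_r}$ if $g_x$ is stable on this frame.

Call an index $i$ \emph{central} if $\Lambda<i\le K-\Lambda$. A central index is a tooth of exactly $MB^{2M}$ combs, one for each choice of $(r,\xi,\eta)$. Group these combs according to $r$ and the digits other than $\xi_r,\eta_r$. Lemmas~\ref{l:comb} and~\ref{l:grid}, applied to each group, show that every $x\in X_i$ is suited by at least half of them.

Now select each comb a random number of times, independently, according to the Poisson distribution with mean $T/(MB^{2M})$. The expected number of selected combs is at most $KT/M$. Call $i$ \emph{served} if it is central and every $x\in X_i$ is suited by some selected comb.

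For a central $i$, the number of selections having $i$ as a tooth is Poisson with mean $T$. Conditioned on this number, these selections are independent and uniform among the combs with tooth $i$. By the $\varepsilon$-net theorem, $i$ is served with probability at least $0.9$.

We partition $X$ as follows. If $i$ is not served, we keep $X_i$ as one part; it is a $v$-clique on $U$. If $i$ is served, we label each $x\in X_i$ with a selected comb that suits it and with the signature of $g_x$ on the corresponding frame. Marks with equal labels form one part. The expected number of parts is at most
\[
2\Lambda+\frac K{10}+2^{d+1}\,\frac{KT}M=\frac{3K}{10}.
\]
We fix an outcome with at most $K/2$ parts.

It remains to check that two marks $x,x'$ with the same label, belonging to arcs $a,b$, satisfy $V(f_a-f_b,U)\ge v$. If they lie in the same $X_i$, this holds by assumption. Otherwise, we may assume that $x\in X_{i_r}$ and $x'\in X_{i_{r'}}$, where $i_r$ and $i_{r'}$ are teeth of their common comb and $r<r'$.

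Put $p=t_{y_0}$ and $q=t_{y_M}$. The interval $[p,q]$ contains $W_{i_r}$, and $X_{i_r}\cup\{t_{i_r}\}$ is a $v$-clique on $W_{i_r}$. So $V(g_x,[p,q])\ge v$. By \eqref{e:pos} and Lemma~\ref{l:V}(i), this number is even. As $v$ is odd, the common signature has at least $v+1$ sign changes. Since $t_{y_r}\le t_{y_{r'-1}}$, Lemma~\ref{l:diff} applies to $g_x$ and $g_{x'}$, and we conclude that
\[
V(f_a-f_b,U)\ge V(g_x-g_{x'},[p,q])\ge v.
\]
This proves the proposition, and with it Theorem~\ref{t:main}.
\proofend

\end{document}
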